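\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1.2in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Om}{\Omega}
\newcommand{\Gam}{\Gamma}
\newcommand{\gam}{\gamma}
\newcommand{\bd}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\cl}[1]{\overline{#1}}
\newcommand{\HH}{\mathcal H}
\newcommand{\TT}{\mathcal T}
\newcommand{\FF}{\mathcal F}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Totally geodesic hypersurfaces in Hilbert geometries]{Closures of totally geodesic hypersurfaces in divisible Hilbert geometries}
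\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Ratner--Shah theorem on closures of totally geodesic hypersurfaces from hyperbolic to convex projective geometry. In a closed strictly convex projective manifold of dimension at least three, every complete totally geodesic hypersurface is compact or dense, and in the second case its geodesics fill a dense subset of the unit tangent bundle. The same holds in the nonstrictly convex 3-manifolds of Benoist, where the only other possibility is to accumulate on the flats and nowhere else. As an application, a closed strictly convex manifold with infinitely many hypersurfaces of bending type is arithmetic hyperbolic.
\end{abstract}

\maketitle

\section{Introduction}

Let $M=\Om/\Gam$ be a closed quotient of a properly convex domain $\Om\subset\RP^n$, with $n\geq3$. The geodesic flow of the Hilbert metric follows projective lines, so every projective hyperplane which meets $\Om$ projects to a complete, immersed, totally geodesic hypersurface. We call it a \emph{hyperplane of $M$}. Its unit tangent vectors form a flow-invariant subset of the unit tangent bundle $SM$.

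The flow is Anosov when $\Om$ is strictly convex \cite{Ben1}. Bray \cite{Bray} proved that it is topologically mixing for the \emph{Benoist 3-manifolds}, the closed indecomposable 3-manifolds which are not strictly convex, and Blayac \cite{Bla} developed the theory in rank one. These flows have a great variety of orbit closures. We show that hyperplanes, in contrast, are rigid.

\begin{theorem*}[Theorem \ref{thm:main}]
Let $M$ be a closed strictly convex projective manifold of dimension at least three, or a Benoist 3-manifold. Every hyperplane $P$ of $M$ satisfies one of the following.
\begin{enumerate}[(i)]
\item $P$ is compact.
\item The unit vectors tangent to $P$ are dense in $SM$.
\item $M$ is a Benoist 3-manifold, and the closure of $P$ is the union of $P$ with some of the flat tori and Klein bottles of $M$.
\end{enumerate}
\end{theorem*}

This covers all closed indecomposable convex projective 3-manifolds. For hyperbolic manifolds the theorem is due to Ratner \cite{Rat} and Shah \cite{Shah}, and it has an infinite volume version due to McMullen, Mohammadi and Oh \cite{MMO}. Those proofs use unipotent flows on a homogeneous space of $\mathrm{SO}(n,1)$. No such flow is available here, since the manifolds we consider are not locally symmetric unless they are hyperbolic. Our proof is topological, and it includes the hyperbolic case.

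A single compact hyperplane is enough to upgrade density in $SM$ to density in the bundle of tangent hyperplanes.

\begin{theorem*}[Theorem \ref{thm:grassmann}]
Suppose that $M$ is strictly convex and has a compact hyperplane. Then a closed $\Gam$-invariant set of hyperplanes meeting $\Om$ is either a finite union of discrete orbits or the set of all such hyperplanes.
\end{theorem*}

The closest earlier result that we know is due to Dey, Douba and Tsouvalas \cite{DDT}. In dual terms, they prove that \emph{some} hyperplane has a dense orbit when $\Om$ is strictly convex and $\Gam$ meets the stabilizer of an ellipsoid in a Zariski dense subgroup. The theorems above concern every hyperplane. We also recall that Benoist \cite{Ben4} and Bobb \cite{Bobb} proved compactness and finiteness for the hyperplanes which cut $\Om$ in a simplex.

A \emph{pole} of a compact hyperplane is a point of $\RP^n$, off the hyperplane, which is fixed by its stabilizer. A pole is what one needs in order to bend along an embedded hyperplane \cite{JM}.

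\begin{corollary*}[Corollary \ref{cor:poles}]
If a closed strictly convex projective manifold of dimension at least three has infinitely many compact hyperplanes with a pole, then it is an arithmetic hyperbolic manifold.
\end{corollary*}

Our contribution is that the manifold is hyperbolic. Arithmeticity is then the theorem of Bader, Fisher, Miller and Stover \cite{BFMS}, and of Margulis and Mohammadi \cite{MM} in dimension three. Filip, Fisher and Lowe \cite{FFL} proved an analogue for analytic metrics of negative curvature. We do not know whether the pole can be dispensed with, or whether the second theorem needs a compact hyperplane. Nonstrictly convex manifolds of dimension greater than three are not treated.

The proof builds finite families of hyperplanes which all lie in one pencil. Given such a family, we follow a geodesic along which it contracts until it is as close to its base hyperplane as some other, unrelated hyperplane is. We then turn and follow a second geodesic along which everything expands, and in the limit the new hyperplane has joined the pencil. Its position depends continuously on the endpoint of the second geodesic, and for $n\geq 3$ these endpoints form a connected set. This lets us prescribe the position, and eventually fill an interval. The idea is a relative of the exponential drift of Benoist and Quint \cite{BQ} and of the topological drift of Avila, Crovisier and Wilkinson \cite{ACW}.

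Section \ref{sec:background} contains the background. Section \ref{sec:flats} deals with the flats of a Benoist 3-manifold, and is not needed in the strictly convex case. We carry out the drift argument in Section \ref{sec:recurrence} and deduce the main theorem in Section \ref{sec:closures}. The applications are in Section \ref{sec:applications}.

\section{Background}\label{sec:background}

Let $V=\R^{n+1}$ with $n\geq3$, and let $\Gam$ be a discrete torsion-free group acting cocompactly on a properly convex domain $\Om\subset\mathbb P(V)$. We write $d_\Om$ for the Hilbert metric. Let $C\subset V$ be an open convex cone over $\Om$. We lift $\Gam$ to a group of matrices of determinant $\pm1$ preserving $C$, and we represent points of $\cl\Om$ by vectors of $\cl C$.

Throughout the paper, either $\Om$ is strictly convex, or $n=3$ and $\Om$ is indecomposable and not strictly convex. We call the latter the \emph{Benoist case}.

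\subsection{Benoist's structure theorems}
Let $\TT$ be the set of properly embedded triangles, that is, of open triangles $\Delta\subset\Om$ with $\bd\Delta\subset\bd\Om$. It is empty in the strictly convex case. A point of $\bd\Om$ is \emph{regular} if it does not lie on the boundary of any $\Delta\in\TT$.

\begin{theorem}[{\cite{Ben1,Ben4}; see also \cite[\S\S2--4]{Bray}}]\label{thm:benoist}
The following hold.
\begin{enumerate}[(a)]
\item Distinct triangles of $\TT$ have disjoint closures. Their stabilizers are virtually $\Z^2$, and they project to a finite union $\FF\subset M$ of disjoint tori and Klein bottles. Every nontrivial segment in $\bd\Om$ lies in the boundary of one of them.
\item Each regular point has a unique supporting hyperplane.
\item The action of $\Gam$ on $\bd\Om$ is minimal.
\item A nontrivial $\gam\in\Gam$ which stabilizes no triangle is \emph{hyperbolic}: its eigenvalues of largest and smallest modulus are simple, and their eigenlines $\gam^+,\gam^-$ are regular points. The pairs $(\gam^-,\gam^+)$ are dense in $\bd\Om\times\bd\Om$.
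\end{enumerate}
For strictly convex domains these statements also hold in dimension two.
\end{theorem}

For regular $\xi$, we denote by $\xi^*\in V^*$ a supporting functional at $\xi$ which is positive on $C$. It is unique up to scale, and it is positive on $\cl C\smallsetminus\R\xi$.

\subsection{Hyperplanes}
Let $\HH\subset\mathbb P(V^*)$ be the open set of hyperplanes which meet $\Om$. We write $[\alpha]$ for the hyperplane $\mathbb P(\ker\alpha)$, and $\bd H=H\cap\bd\Om$ for $H\in\HH$. Matrices act on functionals by $\alpha g=\alpha\circ g$, so $[\alpha g]=g^{-1}[\alpha]$. The hyperplanes meeting a given compact subset of $\Om$ form a compact set.

We identify a triangle with its plane and call these elements of $\HH$ \emph{flat}. For a closed $\Gam$-invariant set $X\subset\HH$, the set $X'$ of its accumulation points in $\HH$ is again closed and invariant. A \emph{segment of hyperplanes} is a subset of $\HH$ of the form
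\[
\{[\alpha+t\beta] : |t|\leq\delta\},\qquad \alpha,\beta\text{ independent},\ \delta>0.
\]
Since $\bd[\alpha]$ spans $\ker\alpha$, the open set $\{\xi\in\bd\Om:|\alpha(\xi)|<\delta|\beta(\xi)|\}$ is nonempty. We say that it is \emph{swept} by the segment.

\subsection{Norms and renormalization}
For $p\in\cl C$ let $I_p=\{u\in V: p\pm u\in\cl C\}$. For $p\in C$ define a norm on $V^*$ by
\[
\|h\|_p=\max_{u\in I_p}h(u).
\]
It depends continuously on $p$, and does not decrease when a vector of $\cl C$ is added to $p$. If $h\geq 0$ on $C$ then $\|h\|_p=h(p)$. For $g\in\R_{>0}\Gam$ we have $\|hg\|_p=\|h\|_{gp}$.

\begin{lemma}\label{lem:norms}
Let $p\in C$, let $\xi$ be regular, and let $t\to+\infty$. Then
\begin{enumerate}[(a)]
\item $I_\xi=[-\xi,\xi]$ and $\|h\|_{p+t\xi}/t\to|h(\xi)|$;
\item $C+\R\xi=\{\xi^*>0\}$, and $\|h\|_{p+t\xi}\to\infty$ unless $h\in\R\xi^*$.
\end{enumerate}
\end{lemma}
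\begin{proof}
The point $\xi$ is extremal, so $I_\xi=[-\xi,\xi]$, and the sets $I_{\xi+p/t}$ decrease to $I_\xi$. The only functionals which are nonnegative on the open convex cone $C+\R\xi$ are multiples of $\xi^*$, so this cone is a half-space. Therefore each $u\in\ker\xi^*$ lies in $I_{p+t\xi}$ for large $t$, which gives (b).
\end{proof}

Given any sequence $p_m\in C$, cocompactness provides $g_m\in\R_{>0}\Gam$ such that $g_m^{-1}p_m\to q\in C$ along a subsequence. We call this \emph{renormalizing at $p_m$}, and we pass to subsequences without further comment. If $\|h_m\|_{p_m}$ is bounded, then $h_mg_m$ converges to a functional of $q$-norm $\lim\|h_m\|_{p_m}$. If $p_m=u_m+u_m'$ with $u_m,u'_m\in\bd C$, then $g_m^{-1}u_m$ and $g_m^{-1}u_m'$ converge to nonzero vectors of $\bd C$ with sum $q$.

\section{Properties of the flats}\label{sec:flats}

In this section we are in the Benoist case.

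\subsection{Collars}
Fix $\Delta\in\TT$ with vertices $e_1,e_2,e_3$. Let $A\cong\Z^2$ be the group of elements of $\Gam$ which fix each vertex and act with positive sign on $V/\langle e_1,e_2,e_3\rangle$. It acts cocompactly on $\Delta$. Write $e^{\chi_1},e^{\chi_2},e^{\chi_3}$ for its characters on the vertices and $e^{\chi_4}$ for its character on the quotient. We regard the $\chi_i$ as linear forms on $A\otimes\R$. The next lemma is well known \cite{Ben4,BDL}, and we include the short proof.

\begin{lemma}\label{lem:coords}
We have $\chi_4=a_1\chi_1+a_2\chi_2+a_3\chi_3$ with $a_i>0$ and $\sum a_i=1$. There is an eigenvector $e_4$ of character $e^{\chi_4}$ such that, in the coordinates dual to $e_1,\dots,e_4$, the functions $x_1,x_2,x_3$ are positive on $C$ and
\[
\sup_C\,|x_4|/G=1,\qquad\text{where } G=x_1^{a_1}x_2^{a_2}x_3^{a_3}.
\]
\end{lemma}
\begin{proof}
By Theorem \ref{thm:benoist}(a), a segment of $\bd\Om$ which meets $\bd\Delta$ is contained in $\bd\Delta$. Suppose that $\chi_4(v)\geq\chi_i(v)$ for all $i$ and some $v\neq0$. Take $g_k\in A$ at bounded distance from $kv$. Let $p=e_1+e_2+e_3$, and take $u\in I_p$ outside $\langle e_1,e_2,e_3\rangle$. The images of $p$ and $u$ under $e^{-\chi_4(g_k)}g_k$ are bounded. They subconverge to $p'$ and $u'\in I_{p'}$, with $p'$ over $\bd\Delta$ and $u'\notin\langle e_1,e_2,e_3\rangle$. Then $[p'-u',p'+u']$ is a forbidden segment.

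Hence $\chi_4$ is interior to the triangle spanned by $\chi_1,\chi_2,\chi_3$, and $A$ is diagonalizable. For $i\leq3$, iterating an element on which $\chi_i$ is strictly largest shows that $x_i\geq 0$ on $C$, and so $x_i>0$ since $C$ is open. The function $x_4/G$ is $A$-invariant. If it were unbounded, cocompactness on $\Delta$ would put $e_4$ or $-e_4$ in $\cl C$, and joining this point to $e_1$ would give a forbidden segment. Finally we rescale $e_4$.
\end{proof}

In particular $x_1,x_2,x_3$ are positive on $\cl\Om\smallsetminus\bd\Delta$. On this set define
\[
w_i=\log(x_i/G),\qquad d_\Delta(x,y)=\sum_{i=1}^3a_i|w_i(x)-w_i(y)|.
\]
For $o\in\Om$ and $\xi\in\bd\Delta$ we put $d_\Delta(o,\xi)=\infty$. Then $d_\Delta(o,\cdot)\colon\bd\Om\to[0,\infty]$ is continuous. Nontrivial elements of $A$ act on $w$ by nontrivial translations, so they fix no regular point.

The \emph{collar} of $\Delta$ is $N_\Delta=\{|x_4|<\ep_0G\}$. It is convex because $G$ is concave. These definitions do not depend on choices, so they are $\Gam$-equivariant. Fix $\ep_0$ so small that each closure $\cl{N_\Delta}$ meets $\bd\Om$ only in $\bd\Delta$ and that these closures are pairwise disjoint. The collars form a locally finite family in $\Om$. A ray ending in $\bd\Delta$ eventually stays in $N_\Delta$, since along $p+t\xi$ the coordinate $x_4$ is constant while $G\to\infty$.

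With $B=2\log(2/\ep_0)$ we have, for $x,y\in\cl\Om\smallsetminus\bd\Delta$,
\begin{equation}\label{eq:proj}
[x,y]\cap N_\Delta=\varnothing\quad\Longrightarrow\quad d_\Delta(x,y)\leq B.
\end{equation}
Indeed, normalize $G(x)=G(y)=1$. As $\sum a_iw_i=0$, we get
\[
2/\ep_0\geq G(x+y)\geq\prod_i\max(x_i,y_i)^{a_i}=e^{d_\Delta(x,y)/2}.
\]

\subsection{Tame rays}
A ray or line of $\Om$ is \emph{$R$-tame} if it meets each collar in a set of $d_\Om$-diameter at most $R$. It is \emph{tame} if this holds for some $R$. Limits of $R$-tame rays are $R$-tame, and the endpoints at infinity of tame rays and lines are regular. In the strictly convex case we regard all rays and lines as $0$-tame, and the next lemma is trivial. Its proof uses a standard projection argument in the style of Behrstock's inequality \cite{Beh}.

\begin{lemma}\label{lem:tame}
Let $o_m\to o$ in $\Om$, and let $J_m\subset\bd\Om$ be arcs whose endpoints converge to two distinct regular points. There is $R$ such that, for all large $m$, some ray from $o_m$ to a point of $J_m$ is $R$-tame.
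\end{lemma}
\begin{proof}
For the moment fix any base point $x\in\Om$, and consider the open sets $O_\Delta(r)=\{\xi\in\bd\Om: d_\Delta(x,\xi)>r\}$. Rays from $x$ to $O_\Delta(B)$ meet $N_\Delta$, by \eqref{eq:proj}.

Let $r\geq3B$. Suppose that $\xi\in O_\Delta(r)\cap O_{\Delta'}(B)$ and that $[x,\xi)$ meets $N_\Delta$ before $N_{\Delta'}$. We claim that
\begin{equation}\label{eq:order}
d_\Om(x,N_\Delta)<d_\Om(x,N_{\Delta'})\qquad\text{and}\qquad O_{\Delta'}(B)\subset O_\Delta(r-3B).
\end{equation}
Take $y\in[x,\xi)\cap N_{\Delta'}$. By convexity $[y,\xi)$ misses $N_\Delta$, so $d_\Delta(x,y)>r-B$. By \eqref{eq:proj} again, every $y'\in\cl{N_{\Delta'}}\cap\Om$ satisfies $d_\Delta(x,y')>r-2B\geq B$. Thus $[x,y']$ meets $N_\Delta$, which gives the inequality. If such a $y'$ lies on a ray $[x,\xi')$, then $[y',\xi')$ misses $N_\Delta$, and so $d_\Delta(x,\xi')>r-3B$. This gives the inclusion.

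Now let $r\geq6B$, and take a finite family of sets $O_\Delta(r)$ whose intersection graph is connected. We show by induction that their union lies in $O_{\Delta_0}(r-3B)$, where $\Delta_0$ is a member whose collar is closest to $x$. Remove $\Delta_0$ from the graph. The union over each remaining component lies in some $O_{\Delta'}(r-3B)$, and this set meets $O_{\Delta_0}(r)$. By the inequality in \eqref{eq:order}, a ray to a common point cannot meet $N_{\Delta'}$ first. The inclusion in \eqref{eq:order} then gives $O_{\Delta'}(r-3B)\subset O_{\Delta_0}(r-3B)$. Consequently, an arc covered by the sets $O_\Delta(r)$ lies in a single $O_\Delta(r-3B)$.

Take $x=o_m$, and let $\xi_m^1,\xi_m^2$ be the endpoints of $J_m$, with limits $\xi^1,\xi^2$. Suppose that along a subsequence there are $\Delta_m$ with $d_{\Delta_m}(o_m,\xi^i_m)\to\infty$ for both $i$. The $\xi^i$ are regular, so no triangle occurs infinitely often, and the collars $N_{\Delta_m}$ leave every compact set. But $N_{\Delta_m}$ contains points of both rays $[o_m,\xi_m^i)$. The segments joining these points converge to $[\xi^1,\xi^2]$, which meets $\Om$. This is a contradiction.

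Hence, for some fixed $r$ and all large $m$, the arc $J_m$ contains a point $\xi$ with $d_\Delta(o_m,\xi)\leq r$ for all $\Delta$. By \eqref{eq:proj}, the points where $[o_m,\xi)$ enters and leaves a collar $N_\Delta$ are at $d_\Delta$-distance at most $r+2B$. This bounds their Hilbert distance, because $A$ acts cocompactly on $\cl{N_\Delta}\cap\Om$ and $\TT/\Gam$ is finite.
\end{proof}

\subsection{Planes through edges}
By an \emph{edge} we mean a side of a triangle of $\TT$. The following proof is a non-arithmeticity argument of a familiar kind; compare \cite{Dal}.

\begin{proposition}\label{prop:edges}
Let $X\subset\HH$ be closed and invariant. If some nonflat $H\in X'$ contains two edges, then $X$ contains a segment of hyperplanes.
\end{proposition}
\begin{proof}
The two edges belong to distinct triangles $\Delta$ and $\Delta'$. In the coordinates of $\Delta$ we may assume that the first edge is $[e_2,e_3]$, so $H=[\alpha]$ with $\alpha=x_4-cx_1$ and $c\neq0$. The group $A$ multiplies $c$ by the values of $e^{\chi_4-\chi_1}$. If $\chi_4-\chi_1$ is injective on $A$, these values are dense in $\R_{>0}$ and we are done.

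Otherwise some nontrivial $g\in A$ preserves $H$. Rescaling $g$, and inverting it if necessary, we get from Lemma \ref{lem:coords} that
\[
g=\operatorname{diag}(1,\mu,\nu,1),\qquad \mu>1>\nu>0.
\]
In the same way we may assume that $\Delta'$ provides $b\in\R_{>0}\Gam$ with $\alpha b=\alpha$. The powers of $b$ push $\cl\Delta$ to a vertex of $\Delta'$, so $b\Delta\neq\Delta$. Hence $x_1,x_2,x_3$ are positive on $be_2$ and $be_3$. Let $\Lambda=\langle g,b\rangle$. The orbit $\Lambda e_2$ spans $\ker\alpha$, because $be_2$ has nonzero components in the three eigenlines of $g|_{\ker\alpha}$.

The set $S=\{t\in\R:[\alpha+tx_2]\in X\}$ is invariant under multiplication by $\mu^{\pm1}$. It is closed, since the whole line $[\alpha+\R x_2]$ lies in $\HH$: this is true near $t=0$, and $g$ rescales $t$.

We first show that $S\neq\{0\}$. Choose nonzero $h_m\to0$ in a fixed complement of $\R\alpha$, with $[\alpha+h_m]\in X$ and $h_m/|h_m|\to h$. Choose $\lambda\in\Lambda$ with $h(\lambda e_2)\neq0$, and integers $k_m$ with $\mu^{k_m}|h_m|\to s>0$. Then
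\[
(\alpha+h_m)\lambda g^{k_m}\longrightarrow\alpha+s\,h(\lambda e_2)\,x_2 ,
\]
which gives a nonzero element of $S$.

The same computation with $h_m=t\mu^{-m}x_2$ and $k_m=m$ shows that $x_2(\lambda e_2)S\subset S$ for every $\lambda\in\Lambda$. The set of $s>0$ with $sS\subset S$ is a closed semigroup containing $\mu^{\pm1}$. Closed subsemigroups of a circle are groups, so this set is a group. It contains the numbers
\[
\mu^{-k}x_2(bg^kbe_2)=c_0+\mu^{-k}(c_1+c_2\nu^k)
\]
for large $k$, where $c_0=x_2(be_2)^2>0$ and $c_2=x_2(be_3)\,x_3(be_2)>0$. They converge to $c_0$ and differ from it for large $k$. So the group is not discrete, and equals $\R_{>0}$. Thus $S$ contains a half-line.
\end{proof}

\section{Recurrence behavior of hyperplanes}\label{sec:recurrence}

We return to the general setting. Let $Q\subset\Om$ be a compact set whose translates cover exactly the complement of the collars, and let $\HH_Q$ be the compact set of hyperplanes meeting $Q$. No element of $\HH_Q$ is flat. Every nonflat orbit meets $\HH_Q$: otherwise $H\cap\Om$ would lie in a single collar $N_\Delta$, and $\bd H$ would lie in $\bd\Delta$.

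Let $X\subset\HH$ be closed and invariant, with $X'\not\subset\TT$. By compactness of $\HH_Q$ and Zorn's lemma, there is a set $Y\subset X'$ which is minimal among the closed invariant subsets not contained in $\TT$. The orbit of each nonflat element of $Y$ is dense in $Y$. In this section we fix such a $Y$ and assume:
\begin{equation}\label{eq:oneedge}
\text{no nonflat element of $Y$ contains two edges.}
\end{equation}
This is vacuous in the strictly convex case. It implies that, for nonflat $H\in Y$, the nonregular points of $\bd H$ form a countable set together with at most one edge.

\subsection{Leaving a pencil}

\begin{lemma}\label{lem:leave}
Let $H=[\alpha]\in Y$, and let $\eta\in\bd H$ be regular. Then $H$ is a limit of elements of $X$ outside the pencil $\Pi=\mathbb P\langle\alpha,\eta^*\rangle$.
\end{lemma}
\begin{proof}
Suppose that $X\cap U\subset\Pi$ for an open neighborhood $U$ of $H$. If $\gam^{-1}H\in U$, then $X\cap U\cap\gam^{-1}U$ is infinite, because $\gam^{-1}H\in X'$. It lies in both $\Pi$ and $\gam^{-1}\Pi$, so $\gam\Pi=\Pi$. As $[\eta^*]$ is the only supporting hyperplane in $\Pi$, it follows that $\gam\eta=\eta$.

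Fix $o\in H\cap\Om$, and let $[o,\xi)\subset H$ be a tame ray. Choose $\gam_m\in\Gam$ such that $\gam_mo$ tends to $\xi$ at bounded distance from the ray, and such that $\gam_m^{-1}H\to H_1\in Y$. The limit $H_1$ contains a tame line, so it is not flat. By minimality $\gam^{-1}H_1\in U$ for some $\gam$. Then $\gam_m\gam$ fixes $\eta$ for large $m$, and $\gam_m\gam o\to\xi$.

By Lemma \ref{lem:tame} and \eqref{eq:oneedge} there are infinitely many such $\xi$. On the other hand, the nontrivial elements fixing the regular point $\eta$ are hyperbolic. In a discrete group, hyperbolic elements with a common fixed point share their axis. So the stabilizer of $\eta$ is cyclic, and its orbit accumulates on at most two points. This is a contradiction.
\end{proof}

\subsection{Patterns}

\begin{definition}
A finite set $K\subset\R$ containing $0$ is a \emph{pattern} if there are $[\alpha]\in Y$, a tame line $(\zeta,\eta)\subset[\alpha]$, and a nonzero multiple $\beta$ of $\eta^*$, such that $[\alpha+t\beta]\in X$ for all $t\in K$.
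\end{definition}

Nonzero multiples of patterns are patterns. The next lemma turns any family of very close hyperplanes into a pattern.

\begin{lemma}[Expansion]\label{lem:zoom}
Let $\alpha_m\to\alpha$ with $[\alpha_m],[\alpha]\in Y$, and let $\ep_m\to0$ be positive. For $i$ in a finite set, let $h_m^i\to h^i$ be functionals with $[\alpha_m+\ep_mh_m^i]\in X$. Then every arc $J\subset\bd[\alpha]$ with distinct regular endpoints contains a point $\xi$ such that $\{0\}\cup\{h^i(\xi)\}_i$ is a pattern.
\end{lemma}
\begin{proof}
Choose $p_m\in C\cap\ker\alpha_m$ converging in $C$, and arcs $J_m\subset\bd[\alpha_m]$ converging to $J$. By Lemma \ref{lem:tame} there are $\xi_m\in J_m$ such that the rays $[p_m,\xi_m)$ are $R$-tame, with $R$ independent of $m$. Scale $\xi_m$ so that $p_m=\zeta_m+\xi_m$ with $\zeta_m\in\bd C$. Then $\zeta_m$ is bounded and $\xi_m\to\xi\in J$. The points $\xi_m$ and $\xi$ are regular.

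By Lemma \ref{lem:norms}(a), $\|\alpha_m\|_{\zeta_m+t\xi_m}/t\to0$ as $t\to\infty$. So for large $m$ there is $t_m\geq1$ with
\[
\|\alpha_m\|_{\zeta_m+t_m\xi_m}=\ep_mt_m.
\]
The left side is bounded below, so $t_m\to\infty$. Renormalize at $\zeta_m+t_m\xi_m$, with limit point $q$. We obtain
\[
g_m^{-1}\zeta_m\to\eta',\qquad t_mg_m^{-1}\xi_m\to\zeta',\qquad \frac{\alpha_mg_m}{\ep_mt_m}\to\alpha'.
\]
Here $\|\alpha'\|_q=1$, and the line $(\zeta',\eta')$ lies in $[\alpha']$. So $[\alpha']\in Y$. Since $g_m^{-1}p_m\to\eta'$, this line is a limit of $R$-tame rays, and it is tame.

The maps $g_m/t_m$ preserve $C$ and send a sequence converging to $q$ to a sequence converging to $\xi$. Hence they are bounded, and a limit $T$ satisfies $T(I_q)\subset I_\xi=[-\xi,\xi]$. Thus $Tu=\beta(u)\xi$, where $\beta\geq0$ on $C$ and $\beta(q)=1$. Moreover $T\eta'=\lim\zeta_m/t_m=0$, so $\beta$ is a multiple of $\eta'^*$. Finally,
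\[
\frac{(\alpha_m+\ep_mh_m^i)g_m}{\ep_mt_m}\longrightarrow\alpha'+h^i(\xi)\beta.
\]
This limit vanishes at the regular point $\eta'$ and is not a multiple of $\beta$. So its kernel meets $\Om$, and it defines an element of $X$.
\end{proof}

Applying the lemma with an empty index set shows that $\{0\}$ is a pattern. We come to the key step.

\begin{lemma}[Insertion]\label{lem:insert}
Let $K$ be a pattern. One of the half-lines $(0,\infty)$ and $(-\infty,0)$ has the following property: each of its open subintervals contains a point $s$ such that $K\cup\{s\}$ is a pattern.
\end{lemma}
\begin{proof}
Let $\alpha,\beta,\zeta,\eta$ realize $K$. Changing the signs of $K$ and $\beta$, and rescaling $\zeta$, we may assume that $\beta(\zeta)=1$. Then $\|\beta\|_{\zeta+t\eta}=1$ for all $t>0$. By Lemma \ref{lem:leave} there are $\alpha_m'\to\alpha$ with $[\alpha_m']\in X$ and $\alpha_m'\notin\langle\alpha,\beta\rangle$.

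\smallskip
\emph{Step 1: matching the scales.} For $t\geq1$ let
\[
D_m(t)=\min_{c\in\R}\|c\alpha_m'-\alpha\|_{\zeta+t\eta}.
\]
This function is continuous and nondecreasing in $t$, and for fixed $t$ it tends to $0$ as $m\to\infty$. For fixed $m$ it is unbounded. Otherwise the minimizers would be bounded, and a limit $c$ would keep $\|c\alpha_m'-\alpha\|_{\zeta+t\eta}$ bounded. Lemma \ref{lem:norms}(b) would then give $c\alpha_m'-\alpha\in\R\beta$, which is impossible.

So for large $m$ there is $t_m$ with $D_m(t_m)=1$, and $t_m\to\infty$. Put $p_m=\zeta+t_m\eta$, and let $k_m=c_m\alpha_m'-\alpha$ realize the minimum. Since $\|k_m\|_{\zeta+\eta}\leq1$, the numbers $c_m$ are bounded. Therefore
\[
k_m(\zeta)=c_m\alpha_m'(\zeta)\to0.
\]
By Lemma \ref{lem:norms}(b), $\ep_m=1/\|\alpha\|_{p_m}$ tends to $0$. In particular $c_m\neq0$ for large $m$.

Renormalize at $p_m$, with limit point $q$. We obtain limits
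\begin{gather*}
\alpha_m:=\ep_m\alpha g_m\to\alpha_\infty,\qquad\beta g_m\to\beta_\infty,\qquad k_mg_m\to h,\\
g_m^{-1}\zeta\to\zeta_\infty,\qquad t_mg_m^{-1}\eta\to\eta_\infty.
\end{gather*}
The line $(\zeta_\infty,\eta_\infty)$ is tame and lies in $[\alpha_\infty]\in Y$. The functional $\beta_\infty$ supports $C$ at $\eta_\infty$, and we have $\beta_\infty(\zeta_\infty)=1$ and $h(\zeta_\infty)=0$. By the choice of $c_m$,
\[
\|k_m+r\ep_m(\alpha+k_m)\|_{p_m}\geq1\qquad\text{for all } r\in\R.
\]
In the limit $\|h+r\alpha_\infty\|_q\geq1$ for all $r$, so $h$ does not vanish identically on $\ker\alpha_\infty$. By invariance, $X$ contains
\begin{equation}\label{eq:family}
[\alpha_m+\ep_m t\beta g_m]\quad(t\in K)\qquad\text{and}\qquad[\alpha_m+\ep_mk_mg_m].
\end{equation}

\smallskip
\emph{Step 2: choosing where to expand.} Since $n\geq3$, there is a three-dimensional subspace $W\subset\ker\alpha_\infty$ which contains $\zeta_\infty$ and $\eta_\infty$, and on which $h\neq0$. Use the affine chart $\beta_\infty=1$ of $\mathbb P(W)$, with origin $\zeta_\infty$ and vertical direction $\eta_\infty$. In this chart $h$ is a nonzero linear function $ax+by$.

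By Lemma \ref{lem:norms}(b), every vertical line meets $\Om$. The only point of $\cl\Om$ at infinity is $\eta_\infty$. Hence $\Om\cap\mathbb P(W)$ is the region above the graph of a convex function $f\colon\R\to\R$, with $f(0)=0$ and $f(x)/|x|\to\infty$ as $|x|\to\infty$. It follows that $|h|\to\infty$ along both halves $x\geq0$ and $x\leq0$ of the graph. On each half, $h$ therefore takes all values in one of the two half-lines.

The origin is regular, so by \eqref{eq:oneedge} one of the two halves has only countably many nonregular points. Let $I$ be an open subinterval of the corresponding half-line. That half of the graph contains an arc $J$, with distinct regular endpoints, such that $h(J)\subset I$. Apply Lemma \ref{lem:zoom} to $J$ and the family \eqref{eq:family}. Since $\beta_\infty=1$ on $J$, the resulting pattern is $K\cup\{h(\xi)\}$ for some $\xi\in J$.
\end{proof}

\begin{proposition}\label{prop:halfline}
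There are $[\alpha]\in Y$, a point $\eta\in\bd[\alpha]$, and a supporting functional $\beta$ at $\eta$, positive on $C$, such that $X$ contains every hyperplane $[\alpha+t\beta]$ with $t\geq0$ which meets $\Om$. In particular, $X$ contains a segment of hyperplanes.
\end{proposition}
\begin{proof}
Start from $\{0\}$ and apply Lemma \ref{lem:insert} repeatedly. At each step, insert a point in the first unoccupied interval $\pm(j-1,j)$, $j\geq1$, on the side which the lemma offers. After $2N^2$ steps, one side has $N^2$ consecutive occupied intervals. Multiplying by $\pm1/N$ gives a pattern $K_N$ which comes within $1/N$ of every point of $[0,N]$.

Let $\alpha_N,\beta_N,\zeta_N,\eta_N$ realize $K_N$. Changing the signs of both functionals, we may assume that $\beta_N>0$ on $C$. Along $\zeta_N+t\eta_N$ the norm of $\beta_N$ is constant. By Lemma \ref{lem:norms}, the norm of $\alpha_N$ tends to $0$ as $t\to0$ and to $\infty$ as $t\to\infty$. Choose a point of this line where the two norms agree, and divide both functionals by their common norm.

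Renormalizing at these points gives limits $\alpha,\beta,\eta$ and $q$, with $\alpha(\eta)=\beta(\eta)=\alpha(q)=0$ and $\|\alpha\|_q=\beta(q)=1$. So $\alpha$ and $\beta$ are independent, and $[\alpha]\in Y$. Each $[\alpha+t\beta]$ with $t\geq0$ is a limit of elements of $X$, and it meets $\Om$ when $t$ is small.
\end{proof}

\section{Closures of hyperplanes}\label{sec:closures}

\begin{proposition}\label{prop:dichotomy}
Let $X\subset\HH$ be closed and invariant. Then either every accumulation point of $X$ is flat, or every projective line meeting $\Om$ lies in a hyperplane of $X$. In the second case $X$ contains a segment of hyperplanes.
\end{proposition}
\begin{proof}
Suppose that $X'\not\subset\TT$. If \eqref{eq:oneedge} fails, Proposition \ref{prop:edges} gives a segment of hyperplanes in $X$. If it holds, Proposition \ref{prop:halfline} does. The open set swept by this segment contains $\xi=\gam^+$ for some hyperbolic $\gam$. After recentering, the segment contains $[\alpha+t\beta]$ for small $|t|$, where $\alpha(\xi)=0$ and $\beta(\xi)\neq0$.

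Let $\eta=\gam^-$. There is a $\gam$-invariant splitting
\[
V^*=\R\eta^*\oplus V_0\oplus\R\xi^*,\qquad V_0=\{h:h(\xi)=h(\eta)=0\},
\]
in order of strictly decreasing growth under $h\mapsto h\gam^m$. The functional $\beta$ has a nonzero component in $\R\eta^*$, and $\alpha$ has none. Since $[\alpha]$ meets $\Om$, the $V_0$-component of $\alpha$ is nonzero. Thus $|\alpha\gam^m|/|\beta\gam^m|\to0$. Along a subsequence, $\alpha\gam^m/|\alpha\gam^m|\to\alpha'\in V_0$, while $\beta\gam^m/|\beta\gam^m|$ tends to a nonzero multiple of $\eta^*$.

Apply $\gam^m$ to $\alpha+t_m\beta$, where $t_m$ is a fixed multiple of $|\alpha\gam^m|/|\beta\gam^m|$. In the limit we find
\begin{equation}\label{eq:pencil}
[\alpha'+s\eta^*]\in X\qquad\text{for all }s\in\R.
\end{equation}
These hyperplanes do meet $\Om$, since they pass through the regular point $\eta$ and differ from $[\eta^*]$. Every $\zeta\in\bd\Om\smallsetminus\{\eta\}$ lies on one of them, because $\eta^*(\zeta)>0$.

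So every line of $\Om$ with an endpoint in $\Gam\eta$ lies in a hyperplane of $X$. These lines are dense by Theorem \ref{thm:benoist}(c), and lying in a hyperplane of $X$ is a closed condition.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{thm:main}
Let $H\in\HH$, and let $P$ be the image of $H\cap\Om$ in $M$. One of the following holds.
\begin{enumerate}[(i)]
\item The stabilizer of $H$ acts cocompactly on $H\cap\Om$.
\item The unit vectors tangent to $P$ are dense in $SM$.
\item We are in the Benoist case, the closure of $P$ is the union of $P$ with some components of $\FF$, and $P$ is properly immersed over $M\smallsetminus\FF$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $X$ be the closure of $\Gam H$ in $\HH$. If $X'$ is empty, only finitely many translates of $H$ meet a compact fundamental domain, and (i) follows. If $X'\not\subset\TT$, Proposition \ref{prop:dichotomy} shows that every line of $\Om$ is a limit of lines contained in translates of $H$, which is (ii). Otherwise $X$ is the union of $\Gam H$ with some orbits of triangles. A compact subset of $\Om$ disjoint from the triangles then meets only finitely many translates of $H$, and (iii) follows.
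\end{proof}

\section{Applications to density and finiteness}\label{sec:applications}

\begin{corollary}\label{cor:avoid}
For every nonempty open set $O\subset SM$, all but finitely many hyperplanes of $M$ have a tangent vector in $O$.
\end{corollary}
\begin{proof}
The lifts of the remaining hyperplanes form a closed invariant set $X$, and $X'\subset\TT$ by Proposition \ref{prop:dichotomy}. So $X\cap\HH_Q$ is finite. It meets every nonflat orbit in $X$, and $\TT/\Gam$ is finite.
\end{proof}

For example, only finitely many planes of a Benoist 3-manifold are contained in a given component of $M\smallsetminus\FF$, provided that this component is not dense.

\subsection{Density among all hyperplanes}
From now on $\Om$ is strictly convex, so all points of $\bd\Om$ are regular.

\begin{lemma}\label{lem:sweep}
Let $[\alpha_0]\in\HH$. Every segment of hyperplanes contains a $\Gam$-translate of $[\alpha_0+t\eta^*]$, for some $\eta\in\bd[\alpha_0]$ and some $t>0$.
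\end{lemma}
\begin{proof}
Write the segment as $\{[\alpha+s\beta]:|s|\leq\delta\}$. We may assume that the open set $O=\{\xi\in\bd\Om:|\alpha(\xi)|<\delta\beta(\xi)\}$ is nonempty. Let $E$ be the cap $\{\xi\in\bd\Om:\alpha_0(\xi)\geq0\}$. Take a high power $\gam$ of a hyperbolic element with attracting point in $O$ and repelling point outside $E$. Then $\gam E\subset O$. Also $\gam[\alpha_0]$ is too far from a base point of $\Om$ to belong to the segment.

Let $s$ be the maximum of $-\alpha/\beta$ on $\gam E$, so that $|s|<\delta$. The functional $\alpha_1=(\alpha+s\beta)\gam$ is nonnegative on $E$ and vanishes at some $\eta\in E$. Thus it supports the convex set $\cl\Om\cap\{\alpha_0\geq0\}$ at $\eta$. Since it does not support $\Om$, we have $\eta\in\bd[\alpha_0]$ and $\alpha_1=a\alpha_0+t\eta^*$ with $a>0$ and $t\geq0$. Finally $t\neq0$, because $[\alpha_1]\neq[\alpha_0]$.
\end{proof}

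\begin{theorem}\label{thm:grassmann}
Suppose that $\Om$ is strictly convex and that $M$ has a compact hyperplane. Then a closed invariant set $X\subset\HH$ is either a finite union of orbits of lifts of compact hyperplanes, or all of $\HH$.
\end{theorem}
\begin{proof}
If $X'$ is empty, then $X\cap\HH_Q$ is finite and we are in the first case. Suppose that $X'\neq\varnothing$. Let $H_0=[\alpha_0]$ be a lift of a compact hyperplane. Let $\Lambda<\Gam$ be the subgroup preserving $H_0$ and each of its sides. It acts cocompactly on $H_0\cap\Om$.

By Proposition \ref{prop:dichotomy} and Lemma \ref{lem:sweep}, $X$ contains some $[\alpha_0+t\eta^*]$ with $t>0$ and $\eta\in\bd H_0$. Take $p\in C\cap\ker\alpha_0$, and renormalize at $p+m\eta$ using elements $g_m\in\R_{>0}\Lambda$. By Lemma \ref{lem:norms}(b), $\alpha_0g_m$ is a multiple of $\alpha_0$ tending to infinity, while $\eta^*g_m$ stays bounded. So the hyperplanes $[(\alpha_0+t\eta^*)g_m]$ are distinct from $H_0$ and converge to it. Hence $H_0\in X'$.

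We may therefore take $Y=\Gam H_0$ in Section \ref{sec:recurrence}. By Proposition \ref{prop:halfline}, for a suitable choice of sign of $\alpha_0$ there is $\eta\in\bd H_0$ such that
\[
[\alpha_0+t\eta^*]\in X\qquad\text{for all }t\geq0.
\]
The set of such $\eta$ is closed and $\Lambda$-invariant. It is all of $\bd H_0$, by Theorem \ref{thm:benoist}(c) applied to $H_0\cap\Om$. Now Lemma \ref{lem:sweep} shows that $X$ meets every segment of hyperplanes. So $X$ is dense, and $X=\HH$.
\end{proof}

The same conclusion holds, without a compact hyperplane, whenever $\Gam$ acts minimally on the full flags tangent to $\bd\Om$. Indeed, \eqref{eq:pencil} then puts every pencil $[\alpha+\R\eta^*]$ with $[\alpha]\in\HH$ and $\eta\in\bd[\alpha]$ in $X$. This minimality is proved in \cite{DDT} under the hypothesis recalled in the introduction.

\subsection{Hyperplanes with a pole}

\begin{corollary}\label{cor:poles}
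Suppose that $\Om$ is strictly convex and that $M$ has infinitely many compact hyperplanes with a pole. Then $\Om$ is an ellipsoid and $\Gam$ is arithmetic.
\end{corollary}
\begin{proof}
Let $X$ be the set of $H\in\HH$ for which some point $p\in\RP^n$ lies on the supporting hyperplane $[\xi^*]$ for every $\xi\in\bd H$. This set is invariant, and it is closed because $\bd\Om$ is $C^1$.

Let $H$ lift a compact hyperplane with pole $p$, and let $\gam\neq1$ stabilize $H$. Then $\gam^\pm\in H$, so $p$ is an eigenline of $\gam$ other than $\gam^-$. Hence $p$ lies in the invariant complement of $\gam^-$, which is the supporting hyperplane at $\gam^+$. Such points $\gam^+$ are dense in $\bd H$, so $H\in X$. By Theorem \ref{thm:grassmann}, $X=\HH$.

Fix $\eta\in\bd\Om$, and send $[\eta^*]$ to infinity with $\eta$ vertical. Then $\bd\Om\smallsetminus\{\eta\}$ is the graph of a $C^1$, strictly convex, superlinear function $f$ on $\R^{n-1}$. So $\nabla f$ is a homeomorphism of $\R^{n-1}$.

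Let $L\subset\R^{n-1}$ be an affine hyperplane. The vertical hyperplane over $L$ belongs to $X$, and its point $p$ lies on $[\eta^*]$. So $p$ is a direction $(u,s)$, and $\nabla f\cdot u=s$ on $L$. This forces $u\neq0$. Thus $\nabla f$ maps $L$ into an affine hyperplane, and onto it by invariance of domain. Taking intersections, we see that $\nabla f$ maps lines onto lines. Since $n-1\geq2$, the map $\nabla f$ is affine. So $f$ is quadratic and $\Om$ is an ellipsoid.

Finally, a closed hyperbolic manifold of dimension at least three with infinitely many compact totally geodesic hypersurfaces is arithmetic \cite{BFMS}.
\end{proof}

\end{document}
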